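\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\lst}{\mathrm{list}}
\newcommand{\cnt}{\mathrm{count}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\Find}{\textnormal{\textsc{Find}}}
\newcommand{\Remove}{\textnormal{\textsc{Remove}}}
\newcommand{\Assign}{\textnormal{\textsc{Assign}}}
\newcommand{\Touch}{\textnormal{\textsc{Touch}}}

\title{Dynamic Subgraph Connectivity below $m^{2/3}$ Worst-Case Update Time\\ using Fast Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

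\begin{document}
\maketitle

\begin{abstract}
We study dynamic subgraph connectivity: the vertices of an undirected graph with $m$ edges are switched on and off, and a query asks whether two vertices are joined by a path of vertices that are on.

Chan, P\u{a}tra\c{s}cu, and Roditty (FOCS 08) solved this problem with $\Ot(m^{2/3})$ amortized update time and $\Ot(m^{1/3})$ query time. Jin and Xu (STOC 22) showed that the exponent $2/3$ is conditionally optimal for combinatorial algorithms, which left open whether any algorithm can beat it. The known worst-case bounds are higher: $\Ot(m^{3/4})$ with randomization and $\Ot(m^{4/5})$ without.

We give a deterministic algorithm with \emph{worst-case} update time $m^{2/3-\eps+o(1)}$ and query time $O(m^{1/3+\eps})$, where $\eps=10^{-5}$. It also supports edge insertions and deletions. Under the OMv conjecture, the product of these two bounds is optimal up to a factor $m^{o(1)}$. The algorithm builds on the idea with which Assadi and Shah (PODS 25) passed the same exponent for counting $4$-cycles: multiply the matrices of an old phase in the background, and correct the result for recent updates. Without fast matrix multiplication, our algorithm has worst-case update time $m^{2/3+o(1)}$, which matches the lower bound of Jin and Xu.
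\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}

We study connectivity in graphs that undergo vertex updates. The input is an undirected graph $G=(V,E)$ and a set $S\subseteq V$ of \textbf{active} vertices. An update switches one vertex into or out of $S$. A query asks whether two active vertices are connected in the induced subgraph $G[S]$. This problem is called \emph{dynamic subgraph connectivity} \cite{FI00,Cha06}. It models a network whose nodes fail and recover, and dynamic connectivity for several kinds of geometric objects reduces to it \cite{Cha06,CPR11}.

Connectivity under edge updates takes subpolynomial time per operation, even deterministically and in the worst case \cite{CGL20}. Vertex updates are much harder, because one switch can add or remove a constant fraction of the $m$ edges. Chan \cite{Cha06} obtained the first sublinear bound for general graphs, an amortized update time of $O(m^{0.94})$, using fast matrix multiplication. Chan, P\u{a}tra\c{s}cu, and Roditty \cite{CPR11} improved this to $\Ot(m^{2/3})$ in 2008 with a combinatorial algorithm. To our knowledge, their bound is still the best one in terms of $m$. Jin and Xu \cite{JX22} proved a matching conditional lower bound, but only for combinatorial algorithms. This leaves the following question:
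\begin{quote}
Question: Can dynamic subgraph connectivity be solved in time polynomially smaller than $m^{2/3}$ per operation?
\end{quote}

We show that it can, and that neither amortization nor randomization is needed. Throughout the paper, $m$ is an upper bound on $|V|+|E|$.

\begin{theorem}\label{thm:main}
Let $\eps=10^{-5}$. There is a deterministic algorithm for dynamic subgraph connectivity with worst-case update time $m^{2/3-\eps+o(1)}$, worst-case query time $O(m^{1/3+\eps})$, and preprocessing time $O(m^{4/3-5\eps})$. An update may switch a vertex, insert an edge, or delete an edge.
\end{theorem}

Table~\ref{tab:results} compares this with earlier work. The gain over the amortized bound of \cite{CPR11} is very small, and its interest is that it rules out $2/3$ as the exponent of the problem. The gain over the earlier worst-case bounds is much larger.

\begin{table}[h]
\centering
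\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Reference} & \textbf{Update} & \textbf{Query} & \textbf{Guarantee}\\
\hline\hline
Chan \cite{Cha06} & $O(m^{0.94})$ & $\Ot(m^{1/3})$ & amortized, deterministic\\
Chan, P\u{a}tra\c{s}cu, Roditty \cite{CPR11} & $\Ot(m^{2/3})$ & $\Ot(m^{1/3})$ & amortized, deterministic\\
Duan \cite{Dua10} & $\Ot(m^{4/5})$ & $\Ot(m^{1/5})$ & worst-case, deterministic\\
Duan, Zhang \cite{DZ17} & $\Ot(m^{3/4})$ & $\Ot(m^{1/4})$ & worst-case, Monte Carlo\\
\hline
Theorem~\ref{thm:main} & $m^{2/3-\eps+o(1)}$ & $O(m^{1/3+\eps})$ & worst-case, deterministic\\
\hline
\end{tabular}
\caption{Bounds for dynamic subgraph connectivity in terms of $m$.}
\label{tab:results}
\end{table}

\paragraph{Existing Lower Bounds.}
Henzinger, Krinninger, Nanongkai, and Saranurak \cite{HKNS15} showed that, under the Online Matrix-Vector (OMv) conjecture, no algorithm with polynomial preprocessing has update time $O(m^{\alpha-\eta})$ and query time $O(m^{1-\alpha-\eta})$ for constants $0<\alpha<1$ and $\eta>0$. So a faster update must be paid for by a slower query, and the query exponent in Theorem~\ref{thm:main} is the best possible for its update time. Whether both operations can be done in time close to $m^{1/2}$ remains open.

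Jin and Xu \cite{JX22} showed that, under the combinatorial $4$-clique hypothesis, no combinatorial algorithm with polynomial preprocessing has update time $O(m^{2/3-\eta})$ and query time $O(m^{1-\eta})$. This indicates that Theorem~\ref{thm:main} needs fast matrix multiplication. Their bound was previously matched only with amortization. A simpler version of our algorithm matches it in the worst case.

\begin{theorem}\label{thm:comb}
There is a deterministic algorithm for the same operations that does not use fast matrix multiplication and has worst-case update time $m^{2/3+o(1)}$, worst-case query time $O(m^{1/3})$, and preprocessing time $\Ot(m^{4/3})$.
\end{theorem}

Theorem~\ref{thm:main} also improves the update time for connectivity among axis-parallel boxes (Section~\ref{sec:boxes}).

\subsection*{Our Techniques}

Our starting point is the algorithm of Assadi and Shah \cite{AS25} for counting $4$-cycles. They split the updates into phases and count the paths among old edges by fast matrix multiplication, spreading this work over a later phase. A deletion never changes a finished product. It is recorded as a negative contribution instead. We follow this plan for paths of the form vertex--component--vertex.

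\paragraph{Algorithm of Previous Work.}
The algorithm of \cite{CPR11} already has phases, of $m^{2/3}$ updates each. It maintains the components formed by the vertices that have been active for the whole phase. Components of total degree above $m^{1/3}$ are few and are kept as explicit nodes. For the others, a table stores how many of them are adjacent to each pair of vertices.

There are three obstacles to improving it. Components split, and the cost of splitting is bounded only on average. The table takes $m^{4/3}$ time to build. Finally, losing one small component can change $m^{2/3}$ of its entries.

\paragraph{Our Algorithm.}
We switch vertices of degree up to about $m^{2/3-\eps}$ edge by edge. Only $h\approx m^{1/3+\eps}$ \emph{heavy} vertices remain, so our table needs only $h$ columns.

To avoid splitting, we replace the components of the old graph by the low-degree hierarchy of Duan and Pettie \cite{DP20}. It gives a fixed family of connected \emph{pieces}. An update destroys only $O(\log m)$ pieces, and their role is taken over by smaller pieces and by a few intervals of Euler tours.

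Building the table then comes down to multiplying a sparse $h^2\times h^2$ matrix, with about $h^3$ nonzero entries, by a dense $h^2\times h$ matrix. The naive method takes $h^4\approx m^{4/3}$ time, and so does any method that writes out the first matrix in full. We get below this by combining two recent results. We cut the matrices into blocks and apply the decomposition behind the thin matrix product of Alman and Vassilevska Williams \cite{AV26}. We multiply the blocks using the rectangular bound of Uzna\'nski \cite{Uzn26}.

The third obstacle is where connectivity differs from counting. Negative contributions let us correct one entry of the table when we read it. Connectivity, however, depends on which of very many entries are still positive, and we cannot read them all. So each entry that we rely on stores one piece as a \emph{witness}, and we read the entry again only when that piece is destroyed. To keep a piece from becoming the witness of too many entries, we regularly \emph{promote} the most used piece. It gets explicit edges, keeps its current entries, and receives no new ones. As a result, every update reads only $\Ot(h)$ entries.

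\paragraph{Related Work.}
Baswana, Chaudhury, Choudhary, and Khan \cite{BCCK16} obtained $\Ot(\sqrt{mn})$ worst-case update time with constant query time on $n$-vertex graphs. Abboud and Vassilevska Williams \cite{AV14} proved earlier conditional lower bounds.

Sensitivity oracles process a single batch of switches. The hierarchy and its use together with Euler tour intervals come from that literature \cite{DP20,LS22}. The closest work there is by Long and Wang \cite{LW24}, who use the hierarchy for batches that switch vertices both off and on.

Our promotion rule is the zeroing game of Dietz and Sleator \cite{DS87}. Setting aside vertices on which many stored paths depend is also a known technique for dynamic shortest paths \cite{PW20}. Our schedule of corrections is the logarithmic method \cite{BS80,OvL81}.

\section{Preliminaries}

\subsection{Notation and Tools}

We work on a word RAM with $O(\log m)$-bit words and store all sets in balanced search trees. The notation $\Ot$ hides factors polylogarithmic in $m$. We write $[k]=\{1,\dots,k\}$, and $e_i$ is the $i$-th unit vector. An \textbf{outer product} is a matrix $xy^{\top}$ where $x$ and $y$ are integer vectors.

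\paragraph{Fast Matrix Multiplication.}
Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. We use the following extension of the bound $\omega\le 9/4$ of \cite{Ope26}; see also \cite{ABZ26}.

\begin{fact}[Uzna\'nski \cite{Uzn26}]\label{fact:fmm}
Over the complex numbers, $\omega(1,\beta,1)\le 1+\beta+\frac{1}{4\beta}$ for all $\frac12\le\beta\le1$.
\end{fact}

Consequently, for every fixed $\eta>0$ and all $0<a/2\le b\le a\le 1$, we can multiply an $n^a\times n^a$ matrix by an $n^a\times n^b$ matrix, both with $O(\log n)$-bit integer entries, in time $O(n^{f(a,b)+\eta})$, where
\begin{equation}\label{eq:f}
f(a,b)=a+b+\frac{a^2}{4b}=2a+\frac{(2b-a)^2}{4b}.
\end{equation}
This step is standard. The exponent is symmetric in its arguments and is the same over all fields of characteristic zero. A fixed rational algorithm, applied recursively with denominators cleared, only produces integers with $O(\log n)$ bits. Rounding $b/a$ up to a fine grid shows that finitely many algorithms cover all $a$ and $b$.

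\paragraph{Graph Tools.}
We use the following result for edge updates. Parallel edges are handled by counters.

\begin{fact}[Chuzhoy et al.\ \cite{CGL20}]\label{fact:conn}
There is a deterministic data structure that starts from an empty graph on $n$ vertices, is initialized in $n^{1+o(1)}$ time, and supports edge insertions, edge deletions, and connectivity queries in $n^{o(1)}$ worst-case time.
\end{fact}

We also use the hierarchy of Duan and Pettie \cite{DP20}, for which almost-linear-time constructions were given in \cite{LS22,LW24}. Appendix~\ref{app:hier} has a short proof of the version we need.

\begin{lemma}\label{lem:hier}
Given a graph with at most $m$ vertices and edges, we can deterministically compute the following in $m^{1+o(1)}$ time: a level in $[p]$ for every vertex, where $p=O(\log m)$, and forests $F_1,\dots,F_p$. Each forest is a subgraph that contains all the vertices and has maximum degree $O(\log^3 m)$. If two vertices of level $i$ are joined by a path whose vertices have level at most $i$, then they lie in the same tree of $F_i$.
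\end{lemma}

\subsection{Parameters}

The algorithm has two constant parameters $0\le\eps\le\delta\le 1/100$. We set
\[
T=m^{2/3-\eps},\qquad h=m^{1/3+\eps},\qquad d=m^{1/3-2\eps},\qquad q=m^{2/3-\delta},
\]
each rounded up to a power of two. Here $T$ is the target update time, $h$ bounds the number of heavy vertices, $d$ is the time allowed for finding a witness, and $q$ is the length of a phase. We will often use that $hd=O(T)$, that $m/h\le T$, and that $h\le q\le T$. The time available in one phase is about $qT=\Theta(m^{4/3-\eps-\delta})$.

\section{Warm-up: When No Item is Removed}\label{sec:warm}

In this section we define the search problem at the core of our algorithm and solve its static version. Section~\ref{sec:remove} uses this solution as a subroutine.

\subsection{Setup}

An instance of \textbf{witness search} is an array $A$ of length $\Ot(m)$. Each cell is blank or holds an \emph{item}, and each item occurs in at most $h$ cells. Each item $\gamma$ comes with a set $\sigma(\gamma)\subseteq[h]$, and these sets have total size $\Ot(m)$. There are two operations.
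\begin{itemize}
\item $\Remove(\gamma)$ removes the item $\gamma$ permanently.
\item $\Find(R,x)$ takes an interval $R$ of $A$ and $x\in[h]$. It returns an item $\gamma$ in $R$ that has not been removed and has $x\in\sigma(\gamma)$, or reports that there is none.
\end{itemize}

We pad $A$ so that its length is a power of two. An interval is \textbf{canonical} if it has the form $((j-1)2^i,\,j2^i]$ with $2^i\ge d$. There are $\Ot(m/d)=\Ot(h^2)$ canonical intervals, and each cell lies in $O(\log m)$ of them. For a canonical interval $R$, let $\cnt(R,x)$ be the number of its cells that hold a valid answer to $\Find(R,x)$. Let $\cnt_0(R,x)$ be this number before any removal. We need the constraint
\begin{equation}\label{con:build}
\boxed{\;4\eps+2\delta\le 0.00038/3.\;}
\end{equation}

\begin{lemma}\label{lem:static}
If \eqref{con:build} holds, then all values $\cnt_0(R,x)$ can be computed in $\Ot(qT)$ time.
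\end{lemma}

\paragraph{High Level Idea.}
The values form the product of a sparse matrix and a dense matrix. We write this product as a sum of two kinds of smaller products. The \emph{shared} ones are dense, but there are fewer of them than blocks in the sparse matrix. The \emph{private} ones are sparse, and together they cost less than the naive method. Cutting into blocks moves the dense products away from the shape $b=a/2$ at which $f(a,b)=2a$. By \eqref{eq:f}, the resulting loss in the exponent is quadratic in the size of the move, while our saving is linear in it.

\subsection{Multiplying a Sparse Matrix by a Dense Matrix}

\begin{lemma}\label{lem:product}
Let $B$ be an $h^2\times h^2$ matrix, given as a list of its $z$ nonzero entries, and let $C$ be an $h^2\times h$ matrix. If all entries are integers with $O(\log h)$ bits, then $BC$ can be computed deterministically in time $O(h^{4-0.00038}+z\,h^{1-0.0003})$.
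\end{lemma}

The next claim is the construction of Alman and Vassilevska Williams \cite{AV26}, which is based on an identity of Sch\"onhage \cite{Sch81}. We need it as an identity between matrices, so we include a proof. For an integer $t\ge1$, let
\[
w=\Big\lfloor\tbinom{100t}{5t}^{1/2}\Big\rfloor,\quad K=w\,3^{95t},\quad D=4^{5t},\quad
g=\sum_{k\le 3t}\tbinom{100t}{k}9^{100t-k},\quad r=\sum_{k<2t}\tbinom{5t}{k}4^{k}.
\]
For $i,j\in[K]$, let $E_{ij}=e_ie_j^{\top}\otimes I_D$. This is a $KD\times KD$ matrix.

\begin{claim}\label{clm:identity}
There is a list of $g$ \emph{shared} outer products such that every $E_{ij}$ is the sum of some of them and of at most $r$ \emph{private} outer products. All entries have absolute value $2^{O(t)}$, and all these decompositions can be written down in time $100^{100t}\,t^{O(1)}$.
\end{claim}

\begin{proof}
\emph{The base identity.} Consider $\mathbb{Z}^7$ with three \emph{outer} basis vectors $e_1,e_2,e_3$ and four \emph{inner} basis vectors $c_{ab}$, $a,b\in[2]$. For $a,b\in[2]$, define
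\[
u_{ab}=v_{ab}=c_{ab},\qquad u_{3b}=-c_{1b}-c_{2b},\qquad v_{a3}=-c_{a1}-c_{a2}.
\]
All other $u_{ab}$ and $v_{ab}$ with $a,b\in[3]$ are zero. Then $\sum_a u_{ab}=0$ for every $b$ and $\sum_b v_{ab}=0$ for every $a$. Also $\sum_{a,b}u_{ab}v_{ab}^{\top}=J$, where $J$ is the projection onto the inner coordinates. Define ten outer products by
\[
P_{ab}=(e_a+u_{ab})(e_b+v_{ab})^{\top}\quad(a,b\in[3]),\qquad P_0=-(e_1+e_2+e_3)(e_1+e_2+e_3)^{\top}.
\]
Let $P_*=\sum_{a,b}P_{ab}$. The mixed terms in this sum cancel, so $P_*+P_0=J$.

\emph{Its tensor power.} We now use $100t$ tensor factors. For a set $Q\subseteq[100t]$ of size $5t$ and strings $a,b\in[3]^{95t}$, let $M_{Q,a,b}$ be the tensor product that has the factor $J$ at every position in $Q$, and the factor $P_{a_sb_s}$ at the $s$-th position outside $Q$.

A basis tensor with exactly $5t$ inner factors is described by a triple $(Q,a,k)$. Here $Q$ is the set of inner positions, $a\in[3]^{95t}$ lists the outer factors, and $k\in[D]$ encodes the inner factors. Restrict $M_{Q,a,b}$ to rows and columns of this kind. A nonzero entry needs both its row and its column to be inner on all of $Q$, and therefore outer everywhere else. On outer coordinates, $P_{a_sb_s}$ equals $e_{a_s}e_{b_s}^{\top}$. Hence the restriction is $\sum_{k}e_{(Q,a,k)}e_{(Q,b,k)}^{\top}$.

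Choose distinct sets $Q_{\alpha\beta}$ of size $5t$ for $\alpha,\beta\in[w]$, and identify $[K]$ with $[w]\times[3]^{95t}$. Define linear maps $\Pi$ and $\Pi'$ by
\[
\Pi\,e_{(Q_{\alpha\beta},a,k)}=e_{(\alpha,a)}\otimes e_k,\qquad
\Pi'\,e_{(Q_{\alpha\beta},b,k)}=e_{(\beta,b)}\otimes e_k,
\]
and let both send all other basis tensors to zero. For $i=(\alpha,a)$, $j=(\beta,b)$, and $Q=Q_{\alpha\beta}$, we get $E_{ij}=\Pi M_{Q,a,b}\Pi'^{\top}$. The map $M\mapsto\Pi M\Pi'^{\top}$ takes outer products to outer products and does not depend on $i$ and $j$. So it suffices to decompose $M_{Q,a,b}$.

\emph{Shared and private terms.} Substitute $J=P_*+P_0$ at each position of $Q$ and expand. There is one term for each set $Y\subseteq Q$ of positions that take $P_*$.

If $|Y|\ge2t$, expand every $P_*$ into its nine summands. Over all such $Y$, this gives distinct tensor products of the ten base matrices, each with at most $3t$ factors $P_0$. There are $g$ tensor products of this form in total, and they are our shared list.

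If $|Y|<2t$, substitute $P_*=J-P_0$ back and collect terms over all such $Y$. The result is an integer combination, with coefficients of absolute value at most $2^{5t}$, of one tensor product for each $Y'\subseteq Q$ with $|Y'|<2t$. This product has $J$ on $Y'$, has $P_0$ on $Q\setminus Y'$, and has the factors $P_{a_sb_s}$ outside $Q$. It is a sum of $4^{|Y'|}$ outer products. This gives at most $r$ private terms.

Finally, $g$ and $K^2$ are at most $10^{100t}$, and $r\le5^{5t}$. We write down $O(g+K^2r)$ vectors of length $7^{100t}$, apply $\Pi$ or $\Pi'$ to each, and record $K^2g$ bits that say which shared terms each $E_{ij}$ uses. This is within the stated time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Let $N=h^2$ and $t=\lceil(\ln N)/5000\rceil$. Appendix~\ref{app:verify} shows that $K=N^{\kappa+o(1)}$ and $D=N^{\lambda+o(1)}$ for constants $\kappa\approx0.02286$ and $\lambda\approx0.00139$, and that
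\begin{equation}\label{eq:numbers}
\frac{g}{K^2}=O(N^{-0.000396}),\qquad \frac rD=O(N^{-0.00015}),\qquad \frac{(\kappa-2\lambda)^2}{2-4\lambda}<0.000203.
\end{equation}
Both $g+K^2r$ and the time in Claim~\ref{clm:identity} are $O(N^{0.1})$.

After padding, cut $B$ into $K\times K$ square blocks $B_{ij}$ of side $\lceil N/K\rceil$. Cut $C$ into $K\times D$ blocks $C_{jk}$ of size $\lceil N/K\rceil\times\lceil h/D\rceil$, and let $\widehat C$ be these $KD$ blocks stacked in one column. The blocks of $BC$, stacked in the same way, are
\[
\sum_{i,j}(E_{ij}\otimes B_{ij})\,\widehat C .
\]
For an outer product $xy^{\top}$ and a block $B'$, we have
$(xy^{\top}\otimes B')\widehat C=x\otimes\big(B'\sum_{j,k}y_{(j,k)}C_{jk}\big)$.
So such a term costs one product of two blocks, plus $O(Nh)$ time. Now substitute the decompositions of Claim~\ref{clm:identity}. The extra $O(Nh)$ costs add up to $O(N^{1.6})$.

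For a private term of $E_{ij}$ we have $B'=B_{ij}$, and we multiply naively, going over the nonzero entries of $B_{ij}$. All private terms together take time $O(z\cdot r\cdot h/D)=O(z\,h^{1-0.0003})$.

For a shared term, $B'$ is the sum of the blocks $B_{ij}$ whose $E_{ij}$ uses that term. Forming all these sums takes $O(zg)=O(zh^{0.2})$ additions. We then do $g$ dense products using \eqref{eq:f} with $a=1-\kappa$ and $b=\frac12-\lambda$. By \eqref{eq:numbers}, the exponent of $N$ in their total time is, up to an arbitrarily small constant, at most
\[
(2\kappa-0.000396)+2(1-\kappa)+\frac{(\kappa-2\lambda)^2}{2-4\lambda}<2-0.000193 .
\]
Hence they take $O(N^{2-0.00019})=O(h^{4-0.00038})$ time.
\end{proof}

\subsection{Data Structures}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
Call an item \emph{thin} if $|\sigma(\gamma)|\le m^{1/3-\eps-\delta}$, and \emph{fat} otherwise. For each cell with a thin item, we add its contribution directly to the $O(\log m)$ canonical intervals that contain the cell. This takes $\Ot(m^{4/3-\eps-\delta})=\Ot(qT)$ time.

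There are $\Ot(m^{2/3+\eps+\delta})=\Ot(h^2m^{\delta-\eps})$ fat items. Let $B[R,\gamma]$ be the number of occurrences of the fat item $\gamma$ in the canonical interval $R$. Let $C[\gamma,x]$ be $1$ if $x\in\sigma(\gamma)$ and $0$ otherwise. The contribution of the fat items is $BC$. The matrix $B$ has $\Ot(h^2)$ rows and $\Ot(m)$ nonzero entries. We cut it into $\Ot(m^{\delta-\eps})$ squares of side $h^2$ and apply Lemma~\ref{lem:product} to each. Since $h\ge m^{1/3}$, the total time is
\[
\Ot\big(m^{\delta-\eps}h^{4-0.00038}+m\,h^{1-0.0003}\big)
=\Ot\big(m^{4/3+3\eps+\delta-0.00038/3}+m^{4/3+\eps-0.0001}\big).
\]
By \eqref{con:build}, both exponents are at most $4/3-\eps-\delta$.
\end{proof}

\subsection{Queries}

The following claim holds with or without removals. Together with Lemma~\ref{lem:static}, it solves the static problem.

\begin{claim}\label{clm:find}
A call to $\Find$ can be answered with $O(\log m)$ evaluations of $\cnt$ and $\Ot(d)$ further time.
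\end{claim}

\begin{proof}
Split the interval into $O(\log m)$ canonical intervals and fewer than $2d$ other cells. Check those cells directly. If none of them gives an answer, look for one of the canonical intervals with positive count. If there is none, report failure. Otherwise, repeatedly move to a half with positive count until the length is $d$, and scan that interval.
\end{proof}

\section{Setup for the Main Algorithm}\label{sec:setup}

The main data structure is built from a \textbf{snapshot} $(G_0,S_0)$ of the input and then receives at most $2q$ updates. We keep writing $G$ and $S$ for the current input. This section defines the objects that the data structure works with.

\paragraph{Classes of Vertices.}
\begin{itemize}
\item A vertex is \textbf{heavy} if its degree in $G_0$ exceeds $2m/h$. There are at most $h$ heavy vertices, and we identify them with elements of $[h]$.
\item All other vertices are \textbf{light}. Their degree stays at most $2m/h+2q=O(T)$.
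\item A light vertex is \textbf{touched} if, since the snapshot, it has been switched or has been an endpoint of an inserted or deleted edge.
\end{itemize}
An untouched light vertex has the same state and the same incident edges as in the snapshot.

\paragraph{Pieces.}
Let $V_0$ be the set of light vertices in $S_0$, and apply Lemma~\ref{lem:hier} to $G_0[V_0]$. For $i\in[p]$, the \textbf{pieces} of level $i$ are the connected components of the subgraph induced by the vertices of level at most $i$. The pieces of level $0$ are the singletons $\{v\}$ with $v\in V_0$. Pieces of different levels count as different, even if they are equal as sets. Each vertex lies in at most $p+1$ pieces.

For a piece $\gamma$, let $\sigma(\gamma)$ be the set of heavy vertices adjacent to it in $G_0$. These sets have total size $\Ot(m)$. If a piece of level $i\ge1$ contains vertices of level $i$, then they all lie in one tree of $F_i$. We call it the \textbf{tree of the piece}.

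A piece is \textbf{damaged} if it contains a touched vertex, and \textbf{intact} otherwise. An intact piece is still active and connected, and it has the same neighbors as in the snapshot.

\paragraph{Groups.}
For every tree of every forest $F_i$, fix an Euler tour, written as a sequence of vertices in which consecutive entries are adjacent. Each vertex has $\Ot(1)$ occurrences over all tours. A tree is \textbf{open} if it contains a touched vertex or is the tree of a damaged piece. A \textbf{run} is a maximal nonempty interval of untouched vertices in the tour of an open tree. The \textbf{groups} are
\begin{itemize}
\item the singletons $\{v\}$ for which $v$ is heavy or touched, whether or not $v$ is active, and
\item the runs.
\end{itemize}
A run is a walk in the current graph whose vertices are all active and light. For each piece or group $X$, we fix one vertex $\rep(X)$ in it. For a run, this is its first vertex.

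\paragraph{The Array.}
For $v\in V$, let $\lst(v)$ be the list of pieces that contain $v$ or a neighbor of $v$ in $G_0$. It has at most $(p+1)(\deg_{G_0}(v)+1)$ entries. Build an array $A$ by first writing $\lst(v)$ for every $v\in V$. Then, for every tour, write the lists of its entries in order. The array has length $\Ot(m)$. For every group $I$, the lists of its vertices form an interval of $A$, which we denote by $\lst(I)$.

Every intact piece will be either \textbf{promoted} or \textbf{available}. At the start, we promote the pieces that occur more than $h$ times in $A$. There are $\Ot(m/h)=\Ot(T)$ of them. Blanking their cells gives an instance of witness search whose items are the available pieces. When we say that a piece occurs in $\lst(I)$, we refer to the array before blanking. A piece that is later damaged or promoted is removed from the instance and never becomes available again.

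For now, we assume that removals are cheap.

\begin{assumption}\label{asm}
Witness search can be solved deterministically with $\Ot(qT)$ preprocessing time, $\Ot(d)$ worst-case time per $\Find$, and $\Ot(T)$ worst-case time per $\Remove$, provided that there are $\Ot(q)$ removals in total.
\end{assumption}

\section{Main Algorithm}\label{sec:main}

In this section we prove the following lemma.

\begin{lemma}\label{lem:main}
Under Assumption~\ref{asm}, dynamic subgraph connectivity with vertex and edge updates can be solved deterministically with $\Ot(qT)$ preprocessing time, $T\cdot m^{o(1)}$ worst-case update time, and $O(h)$ worst-case query time.
\end{lemma}

\paragraph{High Level Idea.}
We maintain an auxiliary graph in which every vertex has degree $\Ot(T)$, so that any vertex can be switched edge by edge. It omits the edges between heavy vertices and untouched light vertices. In their place, a heavy vertex gets at most one edge for each group and each promoted piece. An edge to a group is justified by a witness, which is an intact piece that connects the two.

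\subsection{Phases}\label{sec:phases}

A \textbf{phase} consists of $q$ consecutive updates. As in \cite{AS25}, the expensive work is done in the background on data that no longer changes.

\begin{claim}\label{clm:phases}
To prove Lemma~\ref{lem:main}, it suffices to achieve its bounds for a data structure that receives at most $2q$ updates.
\end{claim}

\begin{proof}
The copy built during preprocessing serves phase $1$. The copy that serves phase $j+1$ uses the input at the start of phase $j$ as its snapshot. We build it during the first half of phase $j$, spending $\Ot(T)$ time per update. During the second half, we give it the $q$ updates of phase $j$, two at a time. It is then up to date, and it receives $q$ more updates while in service.

The snapshot is read from a second copy of the input, which is frozen during the first half of each phase and catches up during the second half. The memory of a retired copy is cleared gradually during the next phase.
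\end{proof}

From now on we consider one such copy.

\subsection{Data Structures}

A \textbf{pair} $(I,x)$ consists of a group $I$ and a heavy vertex $x$. A piece $\gamma$ \textbf{fits} this pair if $\gamma$ occurs in $\lst(I)$ and $x\in\sigma(\gamma)$. A pair stores at most one piece, called its \textbf{witness}, and each piece keeps the set of pairs that store it. We maintain two invariants.
\begin{itemize}
\item[(W1)] The witness of a pair is intact and fits the pair. It may be promoted.
\item[(W2)] If some available piece fits a pair, then the pair has a witness.
\end{itemize}

We also maintain the multigraph $G^+$ on $V$ given in Table~\ref{tab:edges}, ignoring loops. We store its induced subgraph $G^+[S]$ in the data structure of Fact~\ref{fact:conn}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|p{11.5cm}|}
\hline
\textbf{Type} & \textbf{Edges of $G^+$}\\
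\hline\hline
Real & every edge of $G$, except those that join a heavy vertex to an untouched light vertex\\
\hline
Promoted & $(\rep(\gamma),x)$ for every intact promoted piece $\gamma$ and every $x\in\sigma(\gamma)$\\
\hline
Witnessed & $(\rep(I),x)$ for every pair $(I,x)$ that has a witness\\
\hline
\end{tabular}
\caption{The auxiliary graph.}
\label{tab:edges}
\end{table}

The \textbf{load} of a piece is the number of times it has been chosen as a witness. We use two procedures. Whenever they change an object named in Table~\ref{tab:edges}, they also make the corresponding changes to $G^+$ and $G^+[S]$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
$\Assign(I,x)$, for a pair without a witness:
\begin{enumerate}
\item Call $\Find(\lst(I),x)$. If it fails, stop.
\item Make the returned piece the witness of $(I,x)$ and increase its load by one.
\item After every $h$-th execution of Step 2, promote an available piece of maximum load and call $\Remove$ on it. It remains the witness of the pairs that store it.
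\end{enumerate}
$\Touch(v)$, for an untouched light vertex $v$:
\begin{enumerate}
\item Mark $v$ as touched, and mark the pieces containing $v$ as damaged. Call $\Remove$ on those that were available. Every pair whose witness is now damaged loses its witness.
\item Bring the groups up to date: create $\{v\}$, open the trees that must now be open, and cut the runs at the occurrences of $v$. Discard the pairs of groups that no longer exist.
\item Call $\Assign$ on every pair of a new group, and on every remaining pair that lost its witness.
\end{enumerate}
\end{minipage}}
\end{center}

Initially the only groups are the heavy singletons, and we call $\Assign$ on all their pairs. To switch a vertex $v$, we first call $\Touch(v)$ if $v$ is light and untouched. We then change its state and go over its edges in $G^+$ to update $G^+[S]$. To insert or delete an edge, we first call $\Touch$ on its untouched light endpoints. The edge is then of the real type, and we insert or delete it in $G$, $G^+$, and, if both endpoints are active, $G^+[S]$.

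Invariant (W1) holds because $\Find$ returns only available pieces that fit, and damaged witnesses are dropped. For (W2), a pair is left without a witness only if its last call to $\Find$ failed. The set of available pieces only shrinks, so no available piece fits that pair later.

\begin{lemma}\label{lem:update}
The data structures can be built in $\Ot(qT)$ time and updated in $T\cdot m^{o(1)}$ worst-case time.
\end{lemma}

The main point is that no piece is the witness of many pairs. We use an exponential potential to analyze the game of \cite{DS87}.

\begin{claim}\label{clm:load}
Every piece has load $O(h\log m)$ at all times.
\end{claim}

\begin{proof}
Let $\ell_\gamma$ be the load of $\gamma$ divided by $h$. Let $\Phi=\sum_\gamma e^{\ell_\gamma}$, where the sum is over the available pieces. Initially $\Phi\le(p+1)m$.

A \emph{round} consists of $h$ executions of Step 2 of $\Assign$ and the promotion that follows them. Consider the moment just before this promotion. For a piece that is still available, let $a_\gamma$ be the increase of $\ell_\gamma$ during the round, and let $\ell^*$ be the largest $\ell_\gamma$ among these pieces. We have $\sum_\gamma a_\gamma\le1$. Pieces that were damaged during the round only decrease $\Phi$. So $\Phi$ has grown by at most
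\[
\sum_\gamma\big(e^{\ell_\gamma}-e^{\ell_\gamma-a_\gamma}\big)\le\sum_\gamma a_\gamma e^{\ell_\gamma}\le e^{\ell^*}.
\]
The promotion decreases $\Phi$ by exactly $e^{\ell^*}$. Hence $\Phi\le(p+1)m$ at the start of every round, and an available piece always has $\ell_\gamma\le\ln((p+1)m)+1$. A load changes only while its piece is available.
\end{proof}

\begin{claim}\label{clm:touch}
A call to $\Touch$ creates or destroys $\Ot(1)$ groups, promotes $\Ot(1)$ pieces, calls $\Remove$ $\Ot(1)$ times, calls $\Find$ $\Ot(h)$ times, and changes $\Ot(h)$ edges of $G^+$.
\end{claim}

\begin{proof}
At most $p+1$ pieces become damaged. By Claim~\ref{clm:load}, $\Ot(h)$ pairs lose their witness.

At most $2p$ trees become open: those that contain $v$, and the trees of the newly damaged pieces. A tree that was not open had no touched vertex, so its whole tour starts as one run. The $\Ot(1)$ occurrences of $v$ then each cut one run. Hence $\Ot(1)$ groups change, and we find them by keeping the cut positions of each tour in a search tree.

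Each group has at most $h$ pairs, so there are $\Ot(h)$ calls to $\Assign$. They cause $\Ot(1)$ promotions. The vertex $v$ gains at most $h$ real edges, each newly damaged or promoted piece accounts for at most $h$ promoted edges, and each affected pair accounts for $O(1)$ changes to witnessed edges.
\end{proof}

\begin{claim}\label{clm:degree}
There are $\Ot(q)$ calls to $\Remove$ in total, and $G^+$ always has maximum degree $\Ot(T)$.
\end{claim}

\begin{proof}
The initial calls to $\Assign$, of which there are at most $h^2$, promote at most $h\le q$ pieces. Afterwards there are at most $4q$ calls to $\Touch$. By Claim~\ref{clm:touch}, there are $\Ot(q)$ removals and $\Ot(q)$ groups. Including those promoted in Section~\ref{sec:setup}, there are $\Ot(T)$ promoted pieces.

A heavy vertex has at most $h+4q$ real edges. It has at most one edge for each promoted piece and each group, and at most $h$ more as the representative of its own singleton. A light vertex has $O(T)$ real edges. It represents $\Ot(1)$ pieces and groups, each of which gives it at most $h$ edges.
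\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:update}]
By Claim~\ref{clm:degree}, the bounds of Assumption~\ref{asm} apply. By Claim~\ref{clm:touch}, a call to $\Touch$ spends $\Ot(hd+T)=\Ot(T)$ time on witness search and bookkeeping. An update makes at most two such calls and changes $\Ot(T)$ edges of $G^+[S]$. Each change costs $m^{o(1)}$ by Fact~\ref{fact:conn}.

In the preprocessing, witness search takes $\Ot(qT)$ time to set up. The initial calls to $\Assign$ take $\Ot(h^2d+hT)=\Ot(m)$ time. The hierarchy, the pieces, the array, and the $\Ot(m)$ initial edges of $G^+$ take $m^{1+o(1)}$ time.
\end{proof}

\subsection{Queries}

\begin{lemma}\label{lem:query}
A query can be answered in $O(h)$ worst-case time.
\end{lemma}

We first check that $G^+[S]$ creates no false connections.

\begin{claim}\label{clm:sound}
The endpoints of every edge of $G^+[S]$ are connected in $G[S]$.
\end{claim}

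\begin{proof}
This is clear for real edges. For a promoted edge $(\rep(\gamma),x)$, the piece $\gamma$ is intact, so it is active, connected, and adjacent to $x$.

Consider a witnessed edge $(\rep(I),x)$ with witness $\gamma$. The group $I$ is active and connected, since it is a run or consists of the active vertex $\rep(I)$. By (W1), the piece $\gamma$ is intact, is adjacent to $x$, and contains a vertex of $I$ or a neighbor of one. So $I\cup\gamma\cup\{x\}$ is connected in $G[S]$.
\end{proof}

For the converse, a \textbf{light component} is a connected component of the subgraph of $G$ induced by the active light vertices. It is connected in $G^+[S]$ through real edges. We call it \textbf{anchored} if it contains a vertex of some group, in which case it contains that whole group. For an active, untouched light vertex $y$, let $\gamma(y)$ be the intact piece of highest level that contains $y$. It exists because $\{y\}$ is an intact piece.

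\begin{claim}\label{clm:structure}
Let $Z$ be a light component and let $y\in Z$ be untouched. If $Z$ is anchored, then $\gamma(y)$ occurs in $\lst(I)$ for some group $I\subseteq Z$. If $Z$ is not anchored, then $Z=\gamma(y)$.
\end{claim}

\begin{proof}
Let $\gamma=\gamma(y)$ have level $i$. Since $\gamma$ is intact, $\gamma\subseteq Z$. If $\gamma=Z$, both statements hold, because a piece occurs in the list of each of its vertices. So suppose that $\gamma\ne Z$. It suffices to find a vertex $v\in Z$ that belongs to a group and has $\gamma$ in $\lst(v)$, since this also shows that $Z$ is anchored.

\textbf{Case 1: $i=0$.} Let $j$ be the level of the vertex $y$. The piece of level $j$ that contains $y$ is damaged, by the choice of $\gamma$. Its tree is therefore open. This tree contains $y$, so $y$ lies in a run, and we take $v=y$.

\textbf{Case 2: $i\ge1$.} Since $Z$ is connected, some $v\in Z\setminus\gamma$ is adjacent to $\gamma$. It is also adjacent to $\gamma$ in $G_0$, so $\gamma$ occurs in $\lst(v)$. If $v$ is touched, then $\{v\}$ is a group. Otherwise $v\in V_0$. Its level $j$ is greater than $i$, as it would otherwise belong to $\gamma$. The piece of level $j$ that contains $v$ then contains $\gamma$, so it is damaged, by the choice of $\gamma$. Its tree is open and contains $v$, so $v$ lies in a run.
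\end{proof}

\begin{claim}\label{clm:complete}
Let $Z$ be a light component. All active heavy neighbors of $Z$ are connected to each other in $G^+[S]$. If $Z$ is anchored, they are also connected to $Z$ in $G^+[S]$.
\end{claim}

\begin{proof}
Suppose first that $Z$ is anchored. Let $x$ be an active heavy vertex with a neighbor $y\in Z$. If $y$ is touched, then $(y,x)$ is a real edge. Otherwise $x\in\sigma(\gamma(y))$, and by Claim~\ref{clm:structure} the piece $\gamma(y)$ fits a pair $(I,x)$ with $I\subseteq Z$. If the piece is promoted, a promoted edge joins $x$ to $Z$. If it is available, (W2) gives a witnessed edge that joins $x$ to $Z$. This proves both statements for anchored $Z$.

Now suppose that $Z$ is not anchored. It has no touched vertex, so by Claim~\ref{clm:structure} it is an intact piece $\gamma$. Let $x$ and $x'$ be distinct active heavy neighbors of $Z$. If $\gamma$ is promoted, both are adjacent to $\rep(\gamma)$ in $G^+[S]$. Otherwise $\gamma$ is available and fits the pair $(\{x\},x')$, so (W2) gives the edge $(x,x')$.
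\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:query}]
We treat each of the two query vertices $u$ as follows. If $u$ is light and untouched, we find $\gamma(u)$ and scan $\sigma(\gamma(u))$. If this set has an active vertex, we replace $u$ by that vertex, which does not change the correct answer. We then report whether the two resulting vertices are connected in $G^+[S]$. The time is $O(h)+m^{o(1)}=O(h)$.

A positive answer is correct by Claim~\ref{clm:sound}. For the converse, note that each resulting vertex is heavy, or lies in an anchored light component, or lies in a light component with no active heavy neighbor. Indeed, if the light component of $u$ is not anchored, then it equals $\gamma(u)$ by Claim~\ref{clm:structure}, and we have scanned all its heavy neighbors.

Suppose that the resulting vertices are joined by a path in $G[S]$. If the path has no heavy vertex, all its edges are real. Otherwise, cut it at its heavy vertices. Two consecutive heavy vertices are joined by a real edge or are neighbors of the same light component, so they are connected in $G^+[S]$ by Claim~\ref{clm:complete}. If an end of the path is light, its light component has an active heavy neighbor and is therefore anchored. By Claim~\ref{clm:complete}, that end is connected in $G^+[S]$ to the nearest heavy vertex on the path.
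\end{proof}

Lemma~\ref{lem:main} follows from Claim~\ref{clm:phases} and Lemmas~\ref{lem:update} and~\ref{lem:query}.

\section{Getting Rid of Assumption~\ref{asm}: Removing Items}\label{sec:remove}

\subsection{Without Fast Matrix Multiplication}

For $\eps=0$ we have enough time to keep every count up to date.

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Let $\eps=\delta=0$, and store all values $\cnt(R,x)$ explicitly. One cell contributes to $O(h\log m)$ of them. So the table can be built in $\Ot(mh)=\Ot(qT)$ time. An item occupies at most $h$ cells, so it can be removed in $\Ot(h^2)=\Ot(T)$ time. With Claim~\ref{clm:find}, this proves Assumption~\ref{asm}, and Lemma~\ref{lem:main} gives the theorem.
\end{proof}

\subsection{With Fast Matrix Multiplication}

For $\eps>0$, the time $h^2$ for a removal exceeds $T$. We need a second constraint:
\begin{equation}\label{con:remove}
\boxed{\;\delta>4\eps+(2\eps+\delta)^2.\;}
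\end{equation}

\begin{lemma}\label{lem:remove}
Assumption~\ref{asm} holds if \eqref{con:build} and \eqref{con:remove} hold.
\end{lemma}

\paragraph{High Level Idea.}
We never change the table of Lemma~\ref{lem:static}. Like the negative edges of \cite{AS25}, removed items are accounted for separately and subtracted when an entry is read. We collect the removals into batches. If a batch has few cells in an interval, we check those cells one by one. The intervals in which it has many cells are few, and one dense product handles all of them.

\medskip
The \textbf{correction} of a set $\mathcal{B}$ of items at $(R,x)$ is the number of cells in $R$ that hold an item $\gamma\in\mathcal{B}$ with $x\in\sigma(\gamma)$.

\begin{claim}\label{clm:batch}
Suppose that \eqref{con:remove} holds. A set $\mathcal{B}$ of $s=\Ot(q)$ items can be processed in $O(sT)$ time, so that its correction at any canonical interval $R$ and any $x\in[h]$ can be computed in $\Ot(d)$ time.
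\end{claim}

\begin{proof}
The items of $\mathcal{B}$ occupy at most $sh$ cells. For every canonical interval that contains such cells, we make a list of them. The lists have total length $O(sh\log m)$ and take $\Ot(sh)$ time to build. If the list of $R$ has at most $d$ cells, we compute a correction by scanning it.

Call the other intervals \emph{crowded}. There are $\Ot(sh/d)=\Ot(s\,m^{3\eps})$ of them. We store all their corrections. These are the entries of $BC$, where $B[R,\gamma]$ counts the occurrences of $\gamma\in\mathcal{B}$ in the crowded interval $R$, and $C[\gamma,x]$ indicates whether $x\in\sigma(\gamma)$. We compute $BC$ as $\Ot(m^{3\eps})$ products of an $s\times s$ matrix by an $s\times h$ matrix. Let $\eta>0$ be a small constant.

If $s\le h$, each product splits into $\lceil h/s\rceil$ square ones and takes $O(h\,s^{5/4}m^{\eta})$ time by \eqref{eq:f}. The total time per item is $\Ot(m^{3\eps+\eta}h^{5/4})=O(T)$.

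If $s>h$, write $s=m^a$ and $h=m^b$. Then $b=1/3+\eps+o(1)$ and $b<a\le2/3-\delta+o(1)\le 2b$, so \eqref{eq:f} applies. The total time per item is $\Ot(m^{3\eps+f(a,b)-a+\eta})$. The function $f(a,b)-a=b+a^2/(4b)$ is increasing in $a$. Hence the exponent is at most
\[
3\eps+\Big(\frac23-\delta\Big)+\frac{(2\eps+\delta)^2}{4/3+4\eps}+\eta+o(1).
\]
By \eqref{con:remove}, this is less than $2/3-\eps$ when $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:remove}]
In the preprocessing, we apply Lemma~\ref{lem:static} and list the cells of each item.

Number the removals $1,2,\dots$. For each $s=2^i$ and $j\ge1$, the removals with numbers in $((j-1)s,\,js]$ form a \emph{batch} of size $s$. We process this batch by Claim~\ref{clm:batch}, spreading the work evenly over the $s$ removals numbered $js,\dots,(j+1)s-1$. At most one batch of each size is being processed at any time, so a removal takes $O(T\log m)$ time.

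After $k$ removals, the finished batches of size $2^i$ cover exactly the first
\[
k_i=2^i\cdot\max\big\{0,\lfloor(k+1)/2^i\rfloor-1\big\}
\]
removals. We have $k_0=k$ and $k_i-k_{i+1}\in\{0,2^i,2\cdot2^i\}$, and $k_i=0$ once $2^i>k$. So each range $(k_{i+1},k_i]$ consists of at most two finished batches of size $2^i$. This partitions the removed items into $O(\log m)$ finished batches. We get $\cnt(R,x)$ by subtracting their corrections from $\cnt_0(R,x)$, which takes $\Ot(d)$ time. By Claim~\ref{clm:find}, $\Find$ takes $\Ot(d)$ time as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The values $\eps=10^{-5}$ and $\delta=4.1\cdot10^{-5}$ satisfy \eqref{con:build} and \eqref{con:remove}, as we check in Appendix~\ref{app:verify}. Lemmas~\ref{lem:remove} and~\ref{lem:main} give the update and query times. The preprocessing time is $\Ot(qT)=\Ot(m^{4/3-5.1\eps})=O(m^{4/3-5\eps})$.
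\end{proof}

\section{Extending the Algorithm to Axis-Parallel Boxes}\label{sec:boxes}

Consider a set of at most $n$ axis-parallel boxes in a fixed dimension, under insertions and deletions. A query asks whether two boxes are connected in the intersection graph. Chan \cite{Cha06} reduced this problem to subgraph connectivity on a graph with $\Ot(n)$ vertices and edges. In his reduction, a box update becomes an amortized polylogarithmic number of vertex and edge updates, and a query becomes one query. With \cite{CPR11}, this gives $\Ot(n^{2/3})$ amortized update time. We use Theorem~\ref{thm:main} instead, taking new vertices from a pool of isolated ones.

\begin{corollary}
Let $\eps=10^{-5}$. In every fixed dimension, connectivity among at most $n$ axis-parallel boxes can be maintained with $n^{2/3-\eps+o(1)}$ amortized update time and $\Ot(n^{1/3+\eps})$ query time, after $\Ot(n^{4/3-5\eps})$ preprocessing time.
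\end{corollary}

\appendix

\section{A Simple Construction of the Hierarchy}\label{app:hier}

We prove Lemma~\ref{lem:hier} along the outline of \cite{DP20}, using the bitwise splitting trick of Li and Panigrahi \cite{LP20}. We use the result of \cite{BCK23} that an integral maximum flow, and hence a minimum cut, can be computed deterministically in $m^{1+o(1)}$ time in a directed network with $O(m)$ arcs and polynomially bounded integer capacities. Vertex capacities are handled by splitting vertices. In this appendix, $G$ is the graph given in Lemma~\ref{lem:hier}.

\begin{claim}\label{clm:decomp}
Given a set $U$ of vertices of $G$, we can compute in $m^{1+o(1)}$ time a vertex set $X$ with $|X|\le|U|/2$ and a forest $F\subseteq G$ of maximum degree $O(\log^3m)$, such that any two vertices of $U\setminus X$ that are connected in $G-X$ are connected in $F$.
\end{claim}

\begin{proof}
Let $L=\lceil\log_2m\rceil$. We maintain a set $X$ and a subgraph $F'$, both initially empty. We also maintain a partition of $U$ into \emph{clusters}, some of which are \emph{live}. Initially all clusters are live singletons. There are two invariants. First, the vertices of a cluster are connected in $F'$. Second, if a path in $G-X$ joins two different clusters, then both are live.

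While there are $k\ge2$ live clusters, we do the following round. Give the live clusters distinct $L$-bit names. For each bit position and each value of that bit, call the live clusters with this value \emph{senders} and the other live clusters \emph{receivers}. Compute an integral maximum flow in the following network. A source has an arc of capacity $1$ to a node for each sender, and this node has arcs to all vertices of the sender. All vertices of receivers have arcs to a sink. Every vertex of $G$ has capacity $8L$. The edges of $G$ and the remaining arcs have unlimited capacity.

Decompose the flow into paths, discarding cycles, and add the paths to $F'$. A minimum cut has capacity at most $k$, so it contains at most $k/(8L)$ vertices of $G$. Add these to $X$. If a sender sends no flow, its arc from the source is not saturated and so is not in the cut. Then $X$ meets every path from this sender to a receiver.

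After all $2L$ flows, merge the two clusters at the ends of each flow path. The clusters formed by merging are the new live clusters, so there are at most $k/2$ of them. The first invariant still holds. A cluster that stops being live sent no flow in this round. For every other cluster that was live, it was a sender in some flow in which that cluster was a receiver. So $X$ separates the two, and the second invariant still holds.

There are at most $L$ rounds. At the end at most one cluster is live, so no path in $G-X$ joins different clusters. The values of $k$ sum to at most $2|U|$, which gives $|X|\le 2L\cdot 2|U|/(8L)=|U|/2$. Each of the at most $2L^2$ flows adds at most $16L$ to the degree of a vertex in $F'$. We let $F$ be a spanning forest of $F'$, with the remaining vertices of $G$ added as isolated vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hier}]
Let $U_1$ be the set of all vertices. While $U_i\ne\emptyset$, apply Claim~\ref{clm:decomp} to $G$ and $U_i$, and call its outputs $U_{i+1}$ and $F_i$. The sizes halve, so this stops after $p=O(\log m)$ steps. The level of a vertex is the largest $i$ for which it lies in $U_i$. Two vertices of level $i$ belong to $U_i$, and a path whose vertices have level at most $i$ avoids $U_{i+1}$. So if such a path joins them, they lie in the same tree of $F_i$.
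\end{proof}

\section{Verifying Constraints}\label{app:verify}

\subsubsection*{The estimates in \eqref{eq:numbers}}

Let $\ent(x)=-x\ln x-(1-x)\ln(1-x)$. Then $\binom{n}{xn}$ equals $e^{n\cdot\ent(x)}$ up to a factor polynomial in $n$. The following values are correct to within $10^{-4}$:
\[
100\,\ent(0.05)=19.8515,\qquad 100\,\ent(0.03)=13.4742,\qquad 5\,\ent(0.4)=3.3651,
\]
\[
95\ln9=208.7363,\qquad 2\ln 9=4.3944,\qquad 3\ln4=4.1589,\qquad 5\ln 4=6.9315.
\]
Recall that $e^t=\Theta(N^{1/5000})$. The terms of the sums that define $g$ and $r$ increase with $k$, so we bound them by their values at $k=3t$ and $k=2t$ respectively.
\begin{itemize}
\item We have $\kappa=(100\,\ent(0.05)+95\ln9)/10000$, which lies between $0.022858$ and $0.022859$. We have $\lambda=(5\ln4)/5000$, which lies between $0.001386$ and $0.001387$.
\item We have $g/K^2\le t^{O(1)}e^{-ct}$ with $c=100\,\ent(0.05)-100\,\ent(0.03)-2\ln9>1.982$. Since $1.982/5000>0.000396$, the first estimate holds.
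\item We have $r/D\le 2t\,e^{-c't}$ with $c'=3\ln4-5\,\ent(0.4)>0.793$. Since $0.793/5000>0.00015$, the second estimate holds.
\item We have $0<\kappa-2\lambda<0.0201$ and $2-4\lambda>1.994$. Since $0.0201^2/1.994<0.000203$, the third estimate holds. The inequality $\kappa>2\lambda$ also gives $b\ge a/2$ in the proof of Lemma~\ref{lem:product}, as \eqref{eq:f} requires.
\end{itemize}

\subsubsection*{The parameters of Theorem~\ref{thm:main}}

Let $\eps=10^{-5}$ and $\delta=4.1\cdot10^{-5}$.
\begin{itemize}
\item Constraint \eqref{con:build} holds because $4\eps+2\delta=0.000122$, while $0.00038/3>0.000126$.
\item Constraint \eqref{con:remove} holds because $\delta-4\eps=10^{-6}$, while $(2\eps+\delta)^2<4\cdot10^{-9}$.
\end{itemize}

\end{document}
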